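\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}

\begin{document}

\title{The Acyclic-Subgraph Bound in Index Coding:\\ An Almost-Linear Gap to the Broadcast Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In index coding, a sender serves $n$ receivers with one broadcast, and each receiver wants one message and already holds some of the others. The standard lower bound on the broadcast rate $\beta$ is the size $\alpha$ of a maximum acyclic induced subgraph of the side-information graph, which for undirected graphs is the independence number. This paper asks how loose that bound can be when non-linear codes and arbitrarily long messages are allowed. The largest ratio $\beta/\alpha$ previously known to us is about $n^{0.139}$. We show that the worst-case ratio is $n^{1-o(1)}$, by constructing undirected graphs with $\alpha \le 2^{O(\sqrt{\log n})}$ and $\beta \ge n\, 2^{-O(\sqrt{\log n})}$. For every $\epsilon>0$, we also give explicit graphs of bounded independence number with $\beta = \Omega(n^{1-\epsilon})$. Independence number two already allows $\beta = \Omega(n^{1/3})$. The proof resembles the appending technique of Ong, Ho, and Lim. We add decoding requirements until the instance is acyclic, pay for each addition with a conditional mutual information, and arrange the payments into a few telescoping sums.
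\end{abstract}

\section{Introduction}

We study converse bounds for index coding~\cite{birkkol,bbjk}. A sender holds $n$ messages and reaches $n$ receivers over a noiseless broadcast channel. Each receiver requests its own message and has some of the other messages as side information. The \emph{broadcast rate} $\beta$ is the least number of transmitted bits per bit of message length, in the limit of long messages. No formula for it is known.

The most widely used lower bound comes from a decoding chain. Suppose that $\alpha$ receivers can be listed so that none of them knows the message of an earlier one. Given all messages outside the list, the codeword then reveals the listed messages one after another, starting from the last. So $\beta \ge \alpha$. With the longest such list, this is the \emph{maximum-acyclic-induced-subgraph} (MAIS) bound~\cite{bbjk}.

In this paper, we determine the exponent of the worst-case ratio between $\beta$ and the MAIS bound. Blasiak, Kleinberg, and Lubetzky~\cite{bkl11} showed that the ratio can be about $n^{0.139}$, and it is trivially at most $n$. We show that it can be $n^{1-o(1)}$. In our instances every decoding chain has length $n^{o(1)}$, and yet no code improves on uncoded transmission by more than a factor of $n^{o(1)}$.

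We then consider instances whose decoding chains have bounded length, and show that they can still have broadcast rate $\Omega(n^{1-\epsilon})$.

\subsection{Motivation for the comparison}

The MAIS bound is tight for acyclic graphs and for perfect graphs~\cite{bbjk}, and it gives an exact converse for coded caching with uncoded placement~\cite{wtp}. It is therefore natural to ask whether an instance without long decoding chains always has a reasonably short code.

The question also matters for algorithms. The approximation algorithms of Blasiak et al.~\cite{bkl13} and of Chawin and Haviv~\cite{ch} produce a code and compare its length with the MAIS bound. Their approximation factors are $n$ divided by a polylogarithm. Chawin and Haviv suggest seeking better factors through stronger upper and lower bounds on $\beta$. Our result shows that better codes alone cannot give a factor of $n^{1-\epsilon}$ in this way. The lower bound has to be replaced.

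\section{Problem Model and Notation}

An \emph{instance} is specified by the following:
\begin{itemize}
\item a set $\V$ of $n$ indices;
\item for each $v \in \V$, a message $X_v$ that is uniform on $\{0,1\}^{t_v}$, where $t_v \ge 0$ and the messages are independent;
\item for each $v \in \V$, a receiver that wants $X_v$ and knows the messages indexed by a set $\K_v \subseteq \V \setminus \{v\}$.
\end{itemize}
We write $X_\A = (X_v : v \in \A)$. Logarithms are to base two.

\begin{definition}[Index code]
An index code of length $\ell$ is a function $Y = \mathtt{E}(X_\V)$ with values in $\{0,1\}^\ell$ such that, for each $v \in \V$, the message $X_v$ is a function of $(Y, X_{\K_v})$.
\end{definition}

The \emph{side-information graph} $\G$ has vertex set $\V$, and an arc from $v$ to $w$ whenever $w \in \K_v$. If all arcs come in opposite pairs, we regard $\G$ as undirected. Let $\ell^*_t(\G)$ be the shortest codelength when every message has $t$ bits. The broadcast rate is~\cite{bkl13}
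\begin{equation}
\beta(\G) \triangleq \inf_{t \ge 1} \frac{\ell^*_t(\G)}{t} = \lim_{t \to \infty} \frac{\ell^*_t(\G)}{t}.
\end{equation}
A lower bound on $\beta$ thus applies to all codes and all message lengths.

\subsection{Terminology}

Receiver $v$ \emph{lacks} $w$ if $w \notin \K_v \cup \{v\}$. A vertex set is \emph{acyclic} if it can be ordered so that each receiver in it lacks all earlier elements. This happens exactly when the set induces no directed cycle in $\G$. We write $\alpha(\G)$ for the largest size of an acyclic set. In an undirected graph, the acyclic sets are the independent sets. The subgraph induced by $\U \subseteq \V$ is $\G[\U]$.

The quantity that we seek is
\begin{equation}
\Gamma(n) \triangleq \max_\G \frac{\beta(\G)}{\alpha(\G)},
\end{equation}
where the maximum is over undirected graphs with $n$ vertices. The maximum over directed graphs is denoted by $\vec\Gamma(n)$, so $\Gamma(n) \le \vec\Gamma(n) \le n$.

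\section{Existing Results and Our Contributions}

We first review what is known about $\Gamma(n)$. We then describe the earlier ideas that our proof uses or resembles, and list our results.

\subsection{Existing results on the gap}

Upper bounds come from covering $\G$ by cliques and sending one XOR per clique~\cite{birkkol}. A theorem of Erd\H{o}s~\cite{erdos} then gives $\Gamma(n) = O(n/\log^2 n)$. For directed graphs, Blasiak et al.~\cite{bkl13} obtained $O(n \log\log n/\log n)$, and Chawin and Haviv~\cite{ch} improved this to $\vec\Gamma(n) = O(n/\log n)$.

In the other direction, the five-cycle has $\alpha = 2$ and $\beta = 5/2$. Blasiak et al.~\cite{bkl11} showed that its $k$-th lexicographic power has $\alpha = 2^k$ and $\beta = (5/2)^k$. This gives the ratio $n^{1-2\log_5 2} \approx n^{0.139}$. We know of no larger separation in the literature, and of no polynomial lower bound on $\beta$ for graphs with bounded $\alpha$.

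Much more is known for \emph{scalar linear} codes, which can be counted. Over a fixed finite field, almost every graph needs linear codes of length $\Theta(n/\log n)$~\cite{grw}, and graphs of bounded independence number can need linear codes of polynomial length~\cite{haviv}. These results do not bound $\beta$. Indeed, non-linear codes can be shorter than scalar linear codes over a given field by a factor of $n^{1-\epsilon}$~\cite{ls}.

\subsection{Related works on appending and on Ramsey graphs}

Our argument resembles, and takes its terminology from, the method that Ong, Ho, and Lim~\cite{ohl} developed for instances in which each receiver knows a single message. They alter the instance before applying a decoding chain. \emph{Pruning} discards requirements. \emph{Appending} adds a requirement that every code for the original instance already meets. They justify appending by a Markov chain, which shows that some side information is of no use in decoding. The Markov chain is available because their messages are spread over several senders. With one sender, the corresponding conditional mutual information need not vanish, and we will keep it as a price.

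On the combinatorial side, we build on the \emph{super-line graphs} of point--line incidence structures. These were used for explicit Ramsey constructions by Codenotti, Pudl\'ak, and Resta~\cite{cpr} and by Kostochka, Pudl\'ak, and R\"odl~\cite{kpr}, and for Hasse diagrams by Suk and Tomon~\cite{st}. Our graph with independence number two is the complement of a graph of this kind. The counting argument in~\cite{st}, applied to that graph, bounds its clique number, and so rules out short clique-cover codes. We give an entropy argument that rules out all short codes, and we extend the construction to many levels.

\subsection{Our contributions}

\subsubsection{A converse bound}
Theorem~\ref{thm:plan} is a lower bound for arbitrary instances, and contains the MAIS bound as a special case. It appends requirements along a tree whose leaves are the messages. If the prices form $c$ telescoping sums, then the codelength is at least the total message length divided by $c+1$.

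\subsubsection{Instances with a large gap}
We construct graphs on $n = q^L$ vertices for which $c < Lq^2$. They depend on a family of functions. Polynomials give explicit graphs with $\alpha \le L^{4L}$, and random functions give $\alpha \le 2^{14L}$. It follows that $\Gamma(n)$ and $\vec\Gamma(n)$ are both $n^{1-o(1)}$.

\subsubsection{Summary of results}
Table~\ref{tab:results} lists the separations. All the graphs in it are undirected and have $n$ vertices.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{l c c c}
Source & $\alpha$ at most & $\beta$ at least & Explicit?\\
\hline
Blasiak et al.~\cite{bkl11} & $n^{\log_5 2} \approx n^{0.431}$ & $n^{1-\log_5 2} \approx n^{0.569}$ & yes\\
Theorem~\ref{thm:gap} & $2^{O(\sqrt{\log n})}$ & $n\,2^{-O(\sqrt{\log n})}$ & no\\
Corollary~\ref{cor:bounded}, any $L \ge 3$ & $L^{4L}$ & $n^{1-2/L}/(4(L-1))$ & yes\\
Corollary~\ref{cor:bounded}, $L = 3$ & $2$ & $n^{1/3}/8$ & yes
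\end{tabular}
\vspace{1ex}
\caption{Separations between the MAIS bound and the broadcast rate}
\label{tab:results}
\end{table}

\section{Arbitrary Instances: A Lower Bound}

Throughout this section, we fix an instance and an index code $Y$ of length $\ell$.

\subsection{Useful lemmas}

For $\A, \B \subseteq \V$, define
\begin{align}
\rho(\A) &\triangleq H(Y \mid X_{\V \setminus \A}),\\
\rho(\A \mid \B) &\triangleq \rho(\A \cup \B) - \rho(\B)
= I(Y; X_{\A \setminus \B} \mid X_{\V \setminus (\A \cup \B)}). \label{eq:cond}
\end{align}
For disjoint sets, $\rho(\A \mid \B)$ is what the codeword reveals about $X_\A$ to someone who knows every message outside $\A \cup \B$. Note that $\B$ is a set of \emph{unknown} messages. The function $\rho$ and the next two lemmas are standard~\cite{bkl11,abksw}, and we include proofs for completeness.

\begin{lemma}\label{lem:basic}
The following hold for all subsets of $\V$:
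\begin{enumerate}
\item If $\B \subseteq \B'$, then $0 \le \rho(\A \mid \B') \le \rho(\A \mid \B) \le \ell$.
\item $\sum_{j=1}^m \rho(\A_j \mid \B \cup \A_1 \cup \dotsb \cup \A_{j-1}) = \rho(\A_1 \cup \dotsb \cup \A_m \mid \B)$.
\end{enumerate}
\end{lemma}

\begin{IEEEproof}
The function $\rho$ is non-decreasing and takes values in $[0,\ell]$. Since the messages are independent,
\begin{equation*}
\rho(\A) = H(Y, X_{\V \setminus \A}) - \sum_{v \notin \A} t_v.
\end{equation*}
Joint entropy is submodular, and taking complements preserves submodularity. So $\rho$ is submodular. For $\B \subseteq \B'$, we get
\begin{equation*}
\rho(\A \cup \B) + \rho(\B') \ge \rho(\A \cup \B') + \rho((\A \cup \B) \cap \B') \ge \rho(\A \cup \B') + \rho(\B).
\end{equation*}
This proves the first statement. The sum in the second statement telescopes.
\end{IEEEproof}

\begin{lemma}\label{lem:decode}
If receiver $v$ lacks every element of $\B$, then $\rho(\{v\} \mid \B) = t_v$.
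\end{lemma}

\begin{IEEEproof}
The set $\V \setminus (\B \cup \{v\})$ contains $\K_v$. Its messages are independent of $X_v$, and together with $Y$ they determine $X_v$. The claim follows from \eqref{eq:cond}.
\end{IEEEproof}

These lemmas give the MAIS bound. If each of $v_1, \dotsc, v_m$ lacks all the earlier ones, then
\begin{equation}\label{eq:mais}
\sum_{j=1}^m t_{v_j} = \sum_{j=1}^m \rho(\{v_j\} \mid \{v_1, \dotsc, v_{j-1}\}) \le \ell.
\end{equation}

\subsection{A better lower bound by appending}

The argument in \eqref{eq:mais} breaks down when a group $\A$ of receivers knows some earlier messages $\Q$. We would like to append the requirement that $X_\A$ be decoded without $X_\Q$. The code may fail this requirement, and the next lemma bounds the shortfall.

\begin{lemma}[Appending at a price]\label{lem:append}
For all $\A, \B, \Q \subseteq \V$ and all $\D \subseteq \B$,
\begin{equation}
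\rho(\A \mid \B) \le \rho(\A \mid \B \cup \Q) + \rho(\Q \mid \D).
\end{equation}
\end{lemma}

\begin{IEEEproof}
By monotonicity and Lemma~\ref{lem:basic},
\begin{equation*}
\rho(\A \mid \B) \le \rho(\A \cup \Q \mid \B) = \rho(\Q \mid \B) + \rho(\A \mid \B \cup \Q),
\end{equation*}
and $\rho(\Q \mid \B) \le \rho(\Q \mid \D)$.
\end{IEEEproof}

We call $\rho(\Q \mid \D)$ the \emph{price} of the step. It is paid once for the whole group $\A$, however large the group is. It also involves only a part $\D$ of the unknown messages, which we are free to choose. We will choose these parts so that many prices telescope.

\begin{definition}[Appending plan]\label{def:plan}
An appending plan on a non-empty set $\U \subseteq \V$ consists of
\begin{enumerate}
\item a rooted tree whose leaves are the elements of $\U$, with a linear order on the children of each node, and
\item $c \ge 0$ sequences of non-root nodes, in which no node appears more than once in total.
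\end{enumerate}
For a node $p$, let $\V_p$ be the set of leaves in the subtree rooted at $p$. For a non-root node $p$, define two more sets:
\begin{itemize}
\item $\Q_p$ is the union of $\V_{p'}$ over the siblings $p'$ that precede $p$.
\item If $p$ lies in a sequence, $\D_p$ is the union of $\Q_{p'}$ over the nodes $p'$ that precede $p$ in that sequence. Otherwise, $\D_p = \Q_p$.
\end{itemize}
The plan is \emph{valid} if, for every non-root node $p$, every receiver in $\V_p$ lacks every element of $\D_p$.
\end{definition}

Choosing $\U$ prunes the requests of all other receivers. At node $p$, we append the requirement that $\V_p$ be decoded without $\Q_p$. Once this is done at every node, no receiver in $\U$ uses the message of an earlier leaf, and $\U$ has become acyclic.

\begin{theorem}[Arbitrary instances: lower bound]\label{thm:plan}
If an instance has a valid appending plan on $\U$ with $c$ sequences, then every index code for it has length
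\begin{equation}
\ell \ge \frac{1}{c+1} \sum_{v \in \U} t_v.
\end{equation}
\end{theorem}

\begin{IEEEproof}
Let $\B_{\text{root}} = \emptyset$, and let $\B_p = \B_u \cup \D_p$ whenever $p$ is a child of $u$. Put $g(p) = \rho(\V_p \mid \B_p)$. By validity, each leaf $v$ lacks every element of $\B_v$. So Lemma~\ref{lem:decode} gives $g(v) = t_v$.

Let $p$ be a child of $u$. Then
\begin{subequations}
\begin{align}
g(p) &\le \rho(\V_p \mid \B_p \cup \Q_p) + \rho(\Q_p \mid \D_p) \label{eq:step-a}\\
&\le \rho(\V_p \mid \B_u \cup \Q_p) + \rho(\Q_p \mid \D_p). \label{eq:step-b}
\end{align}
\end{subequations}
Here, \eqref{eq:step-a} is Lemma~\ref{lem:append} with $\D_p \subseteq \B_p$, and \eqref{eq:step-b} is Lemma~\ref{lem:basic} with $\B_u \subseteq \B_p$.

Sum \eqref{eq:step-b} over the children of $u$ in their order. By the second part of Lemma~\ref{lem:basic}, the first terms add up to $\rho(\V_u \mid \B_u) = g(u)$. Thus
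\begin{equation*}
\sum_{p \text{ child of } u} g(p) \le g(u) + \sum_{p \text{ child of } u} \rho(\Q_p \mid \D_p).
\end{equation*}
Next, sum over all non-leaf nodes $u$. The value of $g$ at each node other than the root and the leaves appears once on each side and cancels. We are left with
\begin{equation}\label{eq:total}
\sum_{v \in \U} t_v \le g(\text{root}) + \sum_{p \ne \text{root}} \rho(\Q_p \mid \D_p).
\end{equation}

We have $g(\text{root}) \le \ell$. A node that lies in no sequence has price $\rho(\Q_p \mid \Q_p) = 0$. For a sequence $p_1, \dotsc, p_m$, Lemma~\ref{lem:basic} gives
\begin{equation*}
\sum_{j=1}^m \rho(\Q_{p_j} \mid \D_{p_j})
= \sum_{j=1}^m \rho(\Q_{p_j} \mid \Q_{p_1} \cup \dotsb \cup \Q_{p_{j-1}}) \le \ell.
\end{equation*}
So the right-hand side of \eqref{eq:total} is at most $(c+1)\ell$.
\end{IEEEproof}

\begin{remark}
An acyclic set has a valid plan with $c = 0$, in which all leaves are children of the root. So Theorem~\ref{thm:plan} contains \eqref{eq:mais}. For $c > 0$, the receivers below a node in a sequence must lack the messages below the \emph{earlier siblings} of its predecessors. They may know the messages below the predecessors themselves. This is why a long sequence need not produce a long decoding chain.
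\end{remark}

\begin{remark}
Exact decoding is used only in Lemma~\ref{lem:decode}. If each receiver may err with probability $\delta \le 1/2$, then Fano's inequality gives the theorem with $t_v$ replaced by $(1-\delta)t_v - H_{\text{b}}(\delta)$, where $H_{\text{b}}$ is the binary entropy function.
\end{remark}

\section{A Class of Instances with Large Broadcast Rate}

We now fix a plan with few sequences, and withhold side information only between those pairs of receivers for which validity demands it.

\subsection{The construction}

Let $q, L \ge 2$ be integers, and let $\Sigma = \{0, 1, \dotsc, q-1\}$. Words of equal length over $\Sigma$ are ordered lexicographically, and $\prec$ denotes the strict order. For a word $v = v_1 \dotsm v_L$, we write $v_{<h} = v_1 \dotsm v_{h-1}$. A \emph{stem} is a word of length at most $L-1$, possibly empty. Let $f = (f_u)$ be a family of functions $f_u : \Sigma \to \Sigma$, one for each stem $u$.

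\begin{definition}\label{def:graph}
For $v, w \in \Sigma^L$ and $h \in \{1, \dotsc, L\}$, we say that $v$ \emph{misses} $w$ \emph{at level} $h$ if
\begin{enumerate}
\item[(M1)] $w_{<h} \prec v_{<h}$,
\item[(M2)] $w_h < v_h$, and
\item[(M3)] $f_{w_{<h}}(v_h) = f_{v_{<h}}(v_h)$.
\end{enumerate}
The undirected graph $\G_f$ has vertex set $\Sigma^L$. Two distinct words are adjacent unless one of them misses the other at some level.
\end{definition}

Condition (M1) implies $w \prec v$. So a set $\W$ is independent in $\G_f$ if and only if, for all $w \prec v$ in $\W$, the word $v$ misses $w$ at some level.

\subsection{Lower bound}

\begin{theorem}[Broadcast rate: lower bound]\label{thm:rate}
For every family $f$ and every non-empty $\U \subseteq \Sigma^L$,
\begin{equation}
\beta(\G_f[\U]) \ge \frac{|\U|}{(L-1)q^2}.
\end{equation}
\end{theorem}

\begin{IEEEproof}
Take the tree of all words of length at most $L$. The root is the empty word, and the children of a stem $u$ are the words $ua$, in increasing order of $a \in \Sigma$. Give a node $ua$ of length $h$ the \emph{label}
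\begin{equation}\label{eq:label}
(h, a, f_u(a)).
\end{equation}
For each label with $a \ne 0$ that occurs, form one sequence by listing the nodes with that label in lexicographic order. There are $q-1$ such labels with $h = 1$, and at most $q(q-1)$ for each other $h$. Hence
\begin{equation}\label{eq:count}
c + 1 \le q + (L-1)q(q-1) \le (L-1)q^2.
\end{equation}

We check that this plan is valid for $\G_f$. A non-root node $p$ that lies in no sequence is a first child, so $\D_p = \Q_p = \emptyset$. Now let $p = ua$ be a node of length $h$ in a sequence, and let $v \in \V_p$ and $w \in \D_p$. Then $v_{<h} = u$ and $v_h = a$. Also, $w \in \Q_{u'a}$ for some $u' \prec u$ with $f_{u'}(a) = f_u(a)$. This means that $w_{<h} = u'$ and $w_h < a$. So (M1)--(M3) hold, and receiver $v$ lacks $w$.

Finally, a code for $\G_f[\U]$ with $t$-bit messages is a code for $\G_f$ with $t_v = t$ on $\U$ and $t_v = 0$ elsewhere. By Theorem~\ref{thm:plan} and \eqref{eq:count}, its length is at least $t|\U|/((L-1)q^2)$.
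\end{IEEEproof}

\section{Bounding the Independence Number}

Theorem~\ref{thm:rate} holds for every family $f$. In this section, we choose $f$ so that $\alpha(\G_f)$ is bounded in terms of $L$ alone.

\subsection{An explicit choice: polynomials}

Let $q$ be prime, and identify $\Sigma$ with the field of $q$ elements. The \emph{polynomial family} assigns to a stem $u = u_1 \dotsm u_m$ the function
\begin{equation}
f_u(x) = u_1 + u_2 x + \dotsb + u_m x^{m-1},
\end{equation}
and assigns the zero function to the empty stem. The functions of two distinct stems of length $m$ agree in at most $m-1$ points. This is the familiar way of obtaining many sets with small intersections, as in the designs of Nisan and Wigderson~\cite{nw}.

For this family, no word misses another at level~1, because (M1) fails. No word misses another at level~2 either, because (M1) and (M3) contradict each other there.

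\begin{theorem}[Polynomial family: independence number]\label{thm:poly}
For the polynomial family with $L \ge 3$, we have $\alpha(\G_f) \le L^{4L}$. If $L = 3$, then $\alpha(\G_f) \le 2$.
\end{theorem}

\begin{IEEEproof}
For $\J \subseteq \{3, \dotsc, L\}$, call a set $\W$ \emph{$\J$-independent} if, for all $w \prec v$ in $\W$, the word $v$ misses $w$ at a level in $\J$. Let $a_j$ be the largest size of a $\J$-independent set, over all $\J$ of size $j$. Then $a_0 = 1$ and $a_{L-2} = \alpha(\G_f)$. We will split a $\J$-independent set into a few parts, in each of which one level is no longer used.

Let $\W$ be $\J$-independent, where $|\J| = j \ge 1$, and let $h_0 = \min \J$. Group the words of $\W$ by their prefix of length $h_0 - 1$, and order the groups by that prefix. By (M1), each group is $(\J \setminus \{h_0\})$-independent. So the first $j+1$ groups, or all groups if there are fewer, contain at most $(j+1)a_{j-1}$ words in total.

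Suppose that there are further groups. Choose words $w^0, \dotsc, w^j$, one from each of the first $j+1$ groups. A word $v$ in a later group misses each of them at a level in $\J$. As $|\J| = j$, it misses two of them, say $w^i$ and $w^{i'}$, at the same level $h$. By (M3),
\begin{equation}\label{eq:root}
f_{w^i_{<h}}(v_h) = f_{v_{<h}}(v_h) = f_{w^{i'}_{<h}}(v_h).
\end{equation}
The stems $w^i_{<h}$ and $w^{i'}_{<h}$ are distinct, because $h \ge h_0$. So for given $i$, $i'$, and $h$, at most $L-2$ values of $v_h$ satisfy \eqref{eq:root}.

Assign such a pair $(h, v_h)$ to each word $v$ in the later groups. At most $\binom{j+1}{2} j (L-2)$ different pairs are used. By (M2), the words with the same assigned pair $(h, v_h)$ form a $(\J \setminus \{h\})$-independent set. Therefore
\begin{equation*}
a_j \le \left( j + 1 + \binom{j+1}{2} j (L-2) \right) a_{j-1} \le L^4 a_{j-1},
\end{equation*}
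where we used $j \le L-2$. This gives $\alpha(\G_f) \le L^{4L}$.

Now let $L = 3$, and suppose that $w \prec v \prec z$ form an independent set. All three misses occur at level~3. By (M3), the functions $f_{w_{<3}}$ and $f_{v_{<3}}$ agree at $v_3$. They also agree at $z_3$, where both equal $f_{z_{<3}}(z_3)$. But $v_3 \ne z_3$ by (M2), and $w_{<3} \ne v_{<3}$ by (M1). Two distinct affine functions cannot agree in two points.
\end{IEEEproof}

For this family, a simple code comes within a factor of $L-1$ of Theorem~\ref{thm:rate}.

\begin{proposition}[Polynomial family: achievability]\label{prop:achieve}
For the polynomial family with $L \ge 3$,
\begin{equation}
\frac{q^{L-2}}{L-1} \le \beta(\G_f) \le q^{L-2}.
\end{equation}
\end{proposition}

\begin{IEEEproof}
The lower bound is Theorem~\ref{thm:rate}. By (M2), words that agree in positions $3, \dotsc, L$ cannot miss each other at any of these levels. So they form a clique. Send the XOR of the messages in each of these $q^{L-2}$ cliques. Every receiver knows all other terms of the XOR that contains its message.
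\end{IEEEproof}

\subsection{A better choice: sparse families}

The preceding proof loses a power of $L$ at each level. Random functions lose only a constant per level. As in \eqref{eq:label}, a label is a triple in $\{1, \dotsc, L\} \times \Sigma \times \Sigma$. A stem $u$ is \emph{incident} with the label $(h,a,y)$ if $u$ has length $h-1$ and $f_u(a) = y$. The prefixes of a stem include the empty word and the stem itself. A set of stems is \emph{prefix-closed} if it contains all prefixes of its members.

\begin{definition}[Sparse family]
A family $f$ is sparse if the following holds for every prefix-closed set $\T$ of stems and every set $\Lambda$ of labels with $|\T| + |\Lambda| \le \sqrt{q}$: at most $6(|\T| + |\Lambda|)$ pairs in $\T \times \Lambda$ are incident.
\end{definition}

\begin{lemma}\label{lem:sparse}
A sparse family exists whenever $q \ge L$.
\end{lemma}

\begin{IEEEproof}
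See Appendix~\ref{app:sparse}.
\end{IEEEproof}

\begin{theorem}[Sparse family: independence number]\label{thm:sparse}
If $q \ge 2^{32L}$ and $f$ is sparse, then $\alpha(\G_f) \le 2^{14L}$.
\end{theorem}

\begin{IEEEproof}
Suppose that $\W$ is an independent set of size $2^{14L} + 1$. For $v \in \W$, let $\mathcal{O}_v$ consist of the $L$ stems $v_{<h}$ and the $L$ labels $(h, v_h, f_{v_{<h}}(v_h))$, for $h = 1, \dotsc, L$. Let $\T$ and $\Lambda$ be the sets of all stems and all labels that arise in this way. The set $\T$ is prefix-closed, and
\begin{equation*}
|\T| + |\Lambda| \le 2L|\W| \le 2^{16L} \le \sqrt{q}.
\end{equation*}

\emph{Step 1: orienting the incidences.}
We claim that each incident pair $(u,\lambda) \in \T \times \Lambda$ can be assigned either to $\lambda$ or to a prefix of $u$, so that no stem or label receives more than six pairs. Take any set $\mathcal{I}$ of such pairs. The stems available to them form a prefix-closed set $\T' \subseteq \T$, the available labels form a set $\Lambda' \subseteq \Lambda$, and $\mathcal{I} \subseteq \T' \times \Lambda'$. Sparsity gives $|\mathcal{I}| \le 6(|\T'| + |\Lambda'|)$. The claim now follows from Hall's marriage theorem, applied with six copies of each stem and each label.

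Draw an arc $\lambda \to u$ if the pair $(u,\lambda)$ is assigned to $\lambda$, and an arc $u \to \lambda$ otherwise. Fix $v \in \W$. At most $6L$ arcs leave the labels in $\mathcal{O}_v$. An arc that leaves a stem in $\mathcal{O}_v$ comes from a pair assigned to a prefix of that stem, and this prefix is again one of the $L$ stems in $\mathcal{O}_v$. So at most $6L$ arcs leave these stems in total. Let $\mathcal{N}_v$ be the set of elements outside $\mathcal{O}_v$ that receive an arc from $\mathcal{O}_v$. Then $|\mathcal{N}_v| \le 12L$.

\emph{Step 2: random marking.}
We use the counting device of Hansel's lemma~\cite{hansel}. Mark each element of $\T \cup \Lambda$ independently with probability $1/2$. Let $E_v$ be the event that all of $\mathcal{O}_v$ and none of $\mathcal{N}_v$ is marked. Its probability is at least $2^{-14L}$.

These events are pairwise disjoint. To see this, take $w \prec v$ in $\W$, and let $v$ miss $w$ at level $h$. Put
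\begin{equation*}
u = w_{<h} \in \mathcal{O}_w, \qquad \lambda = (h, v_h, f_{v_{<h}}(v_h)) \in \mathcal{O}_v.
\end{equation*}
By (M1), $u \notin \mathcal{O}_v$. By (M2), $\lambda \notin \mathcal{O}_w$. By (M3), $u$ is incident with $\lambda$. If the arc is $\lambda \to u$, then $u \in \mathcal{N}_v \cap \mathcal{O}_w$. If it is $u \to \lambda$, then $\lambda \in \mathcal{N}_w \cap \mathcal{O}_v$. In either case, $E_v$ and $E_w$ cannot both occur.

It follows that $|\W|\, 2^{-14L} \le 1$, a contradiction.
\end{IEEEproof}

\section{The Worst-Case Gap, Special Cases, and an Example}

Combining Theorems~\ref{thm:rate} and~\ref{thm:sparse} gives our main result.

\begin{theorem}[The worst-case gap]\label{thm:gap}
For every sufficiently large $n$, there is an undirected graph $\G$ on $n$ vertices with
\begin{equation}
\alpha(\G) \le 2^{2.5\sqrt{\log n}} \qquad \text{and} \qquad \beta(\G) \ge n\, 2^{-11.5\sqrt{\log n}}.
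\end{equation}
Consequently,
\begin{equation}
n\, 2^{-14\sqrt{\log n}} \le \Gamma(n) \le \vec\Gamma(n) \le n,
\end{equation}
and both $\Gamma(n)$ and $\vec\Gamma(n)$ are $n^{1-o(1)}$.
\end{theorem}

\begin{IEEEproof}
Let $L = \lceil \sqrt{(\log n)/32}\, \rceil$ and $q = 2^{32L}$, so that $q^L \ge n$. Take a sparse family $f$ from Lemma~\ref{lem:sparse}, and let $\G$ be the subgraph of $\G_f$ induced by any $n$ words. Theorem~\ref{thm:sparse} gives $\alpha(\G) \le 2^{14L}$. Theorem~\ref{thm:rate} gives
\begin{equation*}
\beta(\G) \ge \frac{n}{(L-1)2^{64L}} \ge n\, 2^{-65L}.
\end{equation*}
It remains to note that $14/\sqrt{32} < 2.5$ and $65/\sqrt{32} < 11.5$.
\end{IEEEproof}

Keeping $L$ fixed gives graphs of bounded independence number.

\begin{corollary}\label{cor:bounded}
For every $L \ge 3$ and every $n \ge 1$, there is an explicit undirected graph $\G$ on $n$ vertices with
\begin{equation}
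\alpha(\G) \le L^{4L} \qquad \text{and} \qquad \beta(\G) \ge \frac{n^{1-2/L}}{4(L-1)}.
\end{equation}
For $L = 3$, the graph has $\alpha(\G) \le 2$ and $\beta(\G) \ge n^{1/3}/8$.
\end{corollary}

\begin{IEEEproof}
Let $q$ be the least prime with $q \ge n^{1/L}$. By Bertrand's postulate, $q \le 2n^{1/L}$. Take the polynomial family, keep the first $n$ words, and apply Theorems~\ref{thm:rate} and~\ref{thm:poly}.
\end{IEEEproof}

In particular, there is no $\epsilon > 0$ and no function $F$ such that every graph satisfies $\beta \le F(\alpha)\, n^{1-\epsilon}$.

\subsection{An example}

Take the polynomial family with $L = 3$. A word $v_1v_2v_3$ describes the line $y = v_1 + v_2x$ in the affine plane of order $q$, together with its point at $x = v_3$. So the $q^3$ messages are the incident pairs of a non-vertical line and a point. One pair misses another if the other pair has an earlier line, has a point with a smaller $x$-coordinate, and has a line that passes through the point of the first pair. No decoding chain has more than two receivers.

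The appending plan first turns the $q$ messages on each line into a decoding chain. The prices of these steps telescope around each of the $q^2$ points, so they total at most $q^2\ell$. Each of the $q^2$ resulting chains then carries at most $\ell$ bits. With $t$-bit messages, this gives $q^3 t \le 2q^2\ell$. On the other hand, one XOR for each $x$-coordinate satisfies all receivers. So $q/2 \le \beta \le q$, as in Proposition~\ref{prop:achieve}, while the MAIS bound is two.

\section{Discussions and Future Work}

Theorem~\ref{thm:gap} fixes the exponent of $\Gamma(n)$, but it leaves the lower-order factor open. The ratio $n/\Gamma(n)$ lies between $\Omega(\log^2 n)$ and $2^{O(\sqrt{\log n})}$. The next proposition shows that another choice of $q$, $L$, or $f$ in Theorem~\ref{thm:rate} can improve only the constant in the latter exponent.

\begin{proposition}\label{prop:limit}
Let $\gamma = (L-1)q^2$. For every family $f$ and every set $\U$ of $n \ge 1$ words,
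\begin{equation}
\gamma \cdot \alpha(\G_f[\U]) \ge 2^{2\sqrt{\log n} - 2}.
\end{equation}
\end{proposition}

\begin{IEEEproof}
See Appendix~\ref{app:limit}.
\end{IEEEproof}

The exponent for a fixed independence number is also open. An undirected graph with $\alpha \le s$ can be covered by $O(n^{1-1/s})$ cliques, by the Erd\H{o}s--Szekeres bound on Ramsey numbers~\cite{es}. For large fixed $s$, Theorems~\ref{thm:rate} and~\ref{thm:sparse} give such graphs with $\beta \ge n^{1-O(1/\log s)}$. For $s = 2$, the exponent lies between $1/3$ and $1/2$.

Finally, a long sequence in our plan needs two large vertex sets with no edges between them. A uniformly random graph almost never has such sets, so our method says nothing new about its broadcast rate.

\appendices

\section{Proof of Lemma~\ref{lem:sparse}}\label{app:sparse}

Choose all values $f_u(a)$ independently and uniformly from $\Sigma$. Fix an integer $z$ with $1 \le z \le \sqrt{q}$.

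We first count the pairs $(\T,\Lambda)$ with $|\T| + |\Lambda| = z$. List a prefix-closed set of size $\tau$ in order of length. Every stem after the first is an earlier stem followed by one symbol. So there are at most $(zq)^\tau \le q^{3\tau}$ such sets. There are $Lq^2 \le q^3$ labels, and hence at most $q^{3(z-\tau)}$ choices of $\Lambda$. Summing over $\tau$ gives at most $(z+1)q^{3z}$ pairs.

Fix one of them. The set $\T \times \Lambda$ has at most $z^2/4$ elements. Consider any $6z$ of these elements. Either they cannot all be incident, or they prescribe $6z$ different independent values $f_u(a)$. So they are all incident with probability at most $q^{-6z}$. Using $\binom{N}{k} \le (eN/k)^k$, the probability that at least $6z$ elements of $\T \times \Lambda$ are incident is at most
\begin{equation*}
\left( \frac{e z^2/4}{6z} \right)^{6z} q^{-6z} \le \left( \frac{z}{6q} \right)^{6z} \le 6^{-6z} q^{-3z}.
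\end{equation*}
By the union bound, $f$ fails to be sparse with probability at most $\sum_{z \ge 1} (z+1) 6^{-6z} < 1$. \hfill$\blacksquare$

\section{Proof of Proposition~\ref{prop:limit}}\label{app:limit}

We show by induction on $k$ that every set $\U$ of at least $(2\gamma)^k$ words contains an independent set of size $2^k$. This is clear for $k = 0$. Let $k \ge 1$, and put $m = (2\gamma)^{k-1}$.

Use the plan from the proof of Theorem~\ref{thm:rate}, which has at most $\gamma - 1$ sequences. For two consecutive words $w \prec v$ of $\U$, let $p$ be the shortest prefix of $v$ that is not a prefix of $w$. Then $w \in \Q_p$, so $p$ is not a first child, and it lies in a sequence. Also, $v$ is the first word of $\U$ in $\V_p$. Different consecutive pairs therefore give different nodes.

There are $|\U| - 1 \ge 2m(\gamma - 1)$ such nodes, so some sequence contains $2m$ of them. Let their pairs be $(w^1,v^1), \dotsc, (w^{2m},v^{2m})$, in the order of the sequence. Nodes in one sequence have different parents of the same length, so all these words are distinct. As in the proof of Theorem~\ref{thm:rate}, $v^j$ misses $w^i$ whenever $i < j$. Hence there is no edge between $\{w^1, \dotsc, w^m\}$ and $\{v^{m+1}, \dotsc, v^{2m}\}$. By induction, each of these two sets contains an independent set of size $2^{k-1}$. Their union is independent, which completes the induction.

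Now put $x = \log(2\gamma)$ and $k = \lfloor (\log n)/x \rfloor$. Then
\begin{equation*}
\log\big( \gamma \cdot \alpha(\G_f[\U]) \big) \ge (x - 1) + \left( \frac{\log n}{x} - 1 \right) \ge 2\sqrt{\log n} - 2,
\end{equation*}
as required. \hfill$\blacksquare$

\end{document}
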